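\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\bra}[1]{\langle #1 \rangle}
\newcommand{\one}[1]{\mathbf{1}_{#1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}

\title[Rough magnetic potentials]
{Strichartz estimates for wave equations\\
with rough, scaling critical magnetic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H=(i\nabla+A)^2+V\ge0$ on $\R^n$, $n\ge3$, where $V\in L^{n/2}$ and $|A|$ is integrable with respect to the one dimensional Hausdorff content. These conditions are invariant under dilations and translations, and involve no smallness, continuity or pointwise decay. We prove that the wave flow of $H$ satisfies the full set of Strichartz estimates, endpoint included, if and only if zero is neither an eigenvalue nor a resonance.

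The proof combines a uniform resolvent estimate with a transference principle from $-\Delta$ to $H$, and also gives the estimates for the Klein--Gordon and Schr\"odinger flows. A counterexample shows that the condition on $A$ cannot be replaced by $A\in L^r$ for any finite $r$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Kato's theory of smooth operators \cite{Kato} turns uniform resolvent bounds into space-time $L^2$ bounds, and Rodnianski and Schlag \cite{RS} showed how to pass from these to Strichartz estimates. For the magnetic operator
\begin{equation}\label{eq:H}
  H=(i\nabla+A(x))^2+V(x)\quad\text{on }\R^n,\ n\ge3,
\end{equation}
this program was carried out in \cite{DF} for small $A$, and by Erdo\u{g}an, Goldberg and Schlag \cite{EGS} for large $A$ and the Schr\"odinger flow. D'Ancona \cite[Theorem 1.1]{D15} then obtained the non-endpoint estimates for the wave flow, when $H\ge0$ has no eigenvalue or resonance at zero and
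\begin{equation}\label{eq:old}
  |A|+\bra{x}|V|\lesssim\bra{x}^{-1-\epsilon_0},\qquad
  \bra{x}^{1+\epsilon}A\in\dot H^{1/2}_{2n}\cap C^0\quad(0<\epsilon<\epsilon_0).
\end{equation}
The endpoint was announced there without proof. An abstract version of the argument, which also addresses the endpoint, is given in \cite[Appendix A]{Hoshiya}.

Later work has relaxed \eqref{eq:old} in several directions, each at some cost. In \cite{D20} the potentials may have an almost critical singularity at one point, but weighted pointwise bounds are required on $\nabla\cdot A$ and on the tangential part of the magnetic field; the resolvent estimates of \cite{DY} are set in the same framework. Goldberg \cite{Goldberg} removed the half derivative for the non-endpoint Schr\"odinger estimates, for continuous $A$ decaying roughly like $|x|^{-3/2-}$. For bounded discontinuous $A$, weighted $L^2$ resolvent bounds are proved in \cite{Vodev}, \cite{LSV}. When $A=0$, on the other hand, there is a scale invariant theory covering all of $L^{n/2}$ \cite{Mizutani}.

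Our goal is a theory of this last kind for large magnetic potentials. We write $A\in\cA$ if there are balls $B_k$ with radii $r_k$ and numbers $c_k>0$ such that, almost everywhere,
\begin{equation}\label{eq:A}
  |A|\le\sum_k c_k\,r_k^{-1}\one{B_k},
\end{equation}
and $\sum c_k<\infty$. The infimum of $\sum c_k$ is denoted by $\|A\|_{\cA}$. Up to null sets, this is the Choquet space of the one dimensional Hausdorff content \cite{Adams}. The norm is invariant under translations and under $A\mapsto\lambda A(\lambda\,\cdot)$, and
\begin{equation*}
  \|A\|_{L^n}\lesssim\|A\|_{\cA}\lesssim
  \sum_{j\in\mathbb Z}2^j\|A\|_{L^\infty(2^j\le|x|<2^{j+1})}.
\end{equation*}
Since the balls are arbitrary, an element of $\cA$ may be unbounded on every open set.

We always assume that $A\in\cA$ and $V\in L^{n/2}$ are real valued, and define $H$ by its quadratic form on $H^1$. We say that zero is \emph{regular} (neither an eigenvalue nor a resonance) if
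\begin{equation}\label{eq:reg}
  u\in\dot H^1(\R^n),\quad Hu=0\quad\implies\quad u=0 .
\end{equation}

\begin{theorem}\label{the:main}
Let $n\ge3$, $A\in\cA$, $V\in L^{n/2}$ and $H\ge0$. If zero is regular, then
\begin{equation}\label{eq:str1}
  \||D|^{\frac1q-\frac1p}e^{it\sqrt H}f\|_{L^pL^q}\lesssim\|f\|_{\dot H^{1/2}}
\end{equation}
and
\begin{equation}\label{eq:str2}
  \||D|^{\frac1q-\frac1p}\sin(t\sqrt H)H^{-\frac12}g\|_{L^pL^q}\lesssim\|g\|_{\dot H^{-1/2}}
\end{equation}
for all $2\le p\le\infty$, $2\le q<\infty$ with $\frac2p+\frac{n-1}q=\frac{n-1}2$. Conversely, if \eqref{eq:str2} holds for $(p,q)=(\infty,2)$, then zero is regular.
\end{theorem}

For $n\ge4$ this includes the endpoint $p=2$. The Klein--Gordon and Schr\"odinger flows are treated at the same time in Theorem \ref{the:flows}. If $V\ge0$, then \eqref{eq:reg} follows from the diamagnetic inequality, so no spectral assumption is left.

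Scaling alone would suggest $L^n$ in place of $\cA$. This guess is wrong, and the exponent $1$ in the condition $\sum c_k<\infty$ cannot be raised:

\begin{theorem}\label{the:counter}
Let $n\ge3$. There is a compactly supported $A\in\bigcap_{r<\infty}L^r$, with $\|A\|_{L^n}$ as small as we wish, such that for $V=0$ estimate \eqref{eq:str1} fails for each of the above pairs with $p<\infty$. Moreover $A$ satisfies \eqref{eq:A} with balls of bounded overlap and $\sum c_k^{1+\epsilon}<\infty$ for every $\epsilon>0$.
\end{theorem}

In Section \ref{sec:res} we prove a scale and translation invariant resolvent estimate. This requires a Morawetz multiplier adapted to the whole family of balls in \eqref{eq:A}. It also requires a proof that there are no positive eigenvalues or resonances, with no rate of decay at our disposal. In Section \ref{sec:kato} we show that, on a dyadic range of energies, every $L^2\to L^pL^q$ estimate for functions of $-\Delta$ passes to $H$, up to an elliptic remainder. Here no derivative falls on $A$, and $p=2$ plays no special role. Theorems \ref{the:main} and \ref{the:counter} are proved in Section \ref{sec:appl}.

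\begin{remark}
Theorem \ref{the:main} contains \cite[Theorem 1.1]{D15}; for the comparison of the spectral assumptions see Remark \ref{rem:reson}. The potentials of \cite{D20} also lie in $\cA\times L^{n/2}$. We do not cover homogeneous magnetic potentials of degree $-1$, which have been studied by different methods \cite{JZ}, nor the slightly larger classes of electric potentials in \cite{Goldberg}, \cite{Mizutani}.
\end{remark}

\section{The resolvent estimate}\label{sec:res}

We use the notations $D=-i\nabla$, $2^*=\frac{2n}{n-2}$, $2_*=\frac{2n}{n+2}$, $R(z)=(H-z)^{-1}$, $R_0(z)=(-\Delta-z)^{-1}$, and write
\begin{equation*}
  H=-\Delta+W,\qquad W=W_A+Q,\qquad
  W_Au=i\nabla\cdot(Au)+iA\cdot\nabla u,\qquad Q=|A|^2+V.
\end{equation*}
Note that $Q\in L^{n/2}$. The following spaces combine Morrey and Lebesgue norms, in the spirit of \cite{RV} and \cite{IS}.

\begin{definition}
For $\mu>0$ let $\cD_\mu u=(\nabla u,\mu u)$. For $u\in H^1_{loc}$ and $E\subset\R^n$ put
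\begin{equation*}
  \|u\|_{Y_\mu(E)}=\|u\|_{L^{2^*}(E)}
  +\sup_B\,(1+\mu r_B)^{-\frac12}\|\cD_\mu u\|_{L^2(B\cap E)},
\end{equation*}
where $B$ runs over all balls and $r_B$ is the radius. We set $Y_\mu=Y_\mu(\R^n)$, and let $X_\mu$ be the space of $F\in H^{-1}$ for which
\begin{equation*}
  \|F\|_{X_\mu}=\sup\{|(F,v)|:v\in H^1,\ \|v\|_{Y_\mu}\le1\}<\infty.
\end{equation*}
\end{definition}

\begin{theorem}\label{the:res}
If $H\ge0$ and zero is regular, there is a constant $C$ such that
\begin{equation}\label{eq:res}
  \|R(z)F\|_{Y_\mu}\le C\|F\|_{X_\mu},\qquad z\in\mathbb C\setminus\R,\quad \mu=|z|^{1/2}.
\end{equation}
\end{theorem}

We first list some elementary facts. A dilation reduces $X_\mu,Y_\mu$ to $X_1,Y_1$, and comparable values of $\mu$ give equivalent norms. Convolution with an $L^1$ function is bounded on both spaces, and so is multiplication by $g$ if $|g|+\mu^{-1}|\nabla g|\lesssim1$. The $Y_\mu(E)$ norms are lower semicontinuous under weak $H^1_{loc}$ convergence. By Sobolev embedding $\|u\|_{Y_\mu}\lesssim\|\cD_\mu u\|_{L^2}$, whence
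\begin{equation}\label{eq:Hm1}
  \|(\mu^2-\Delta)^{-\frac12}F\|_{L^2}\lesssim\|F\|_{X_\mu}.
\end{equation}
For a ball of radius $r$ we have, using H\"older's inequality when $\mu r\le1$,
\begin{equation}\label{eq:ball}
  \|v\|_{L^2(B\cap E)}\lesssim r(1+\mu r)^{-\frac12}\|v\|_{Y_\mu(E)},
  \qquad
  \|\one BF\|_{X_\mu}\lesssim(r/\mu)^{\frac12}\|F\|_{L^2}.
\end{equation}
Summing over the balls in \eqref{eq:A} gives the basic inequality
\begin{equation}\label{eq:form}
  \int_E\big(|A||\cD_\mu u|+|Q||u|\big)|v|
  \lesssim\kappa(E)\|u\|_{Y_\mu(E)}\|v\|_{Y_\mu(E)},
\end{equation}
where $\kappa(E)=\|\one EA\|_{\cA}+\|\one EQ\|_{L^{n/2}}$. In particular $W:Y_\mu\to X_\mu$ is bounded uniformly in $\mu$. We have
\begin{equation}\label{eq:small}
  \lim_{R\to\infty}\kappa(\{|x|>R\})=0,\qquad
  \lim_{\epsilon\to0}\kappa(B(x_0,\epsilon))=0,
\end{equation}
the latter because $\|\one{B(x_0,\epsilon)}A\|_{\cA}\le\sum c_k\min(1,\epsilon/r_k)$. For any $\epsilon>0$ there is also a splitting into real summands
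\begin{equation}\label{eq:split}
  A=A'+A'',\qquad Q=Q'+Q'',\qquad \|A''\|_{\cA}+\|Q''\|_{L^{n/2}}<\epsilon,
\end{equation}
where $|A'|$ is bounded by a finite partial sum of \eqref{eq:A}, and $Q'$ is bounded with compact support.

Finally, we fix finitely many unit vectors $e$ and real functions $\chi_e\in C_c^\infty$ supported in
\begin{equation*}
  \{\xi:\ \tfrac14<\xi\cdot e<4,\ |\xi-(\xi\cdot e)e|<\tfrac12\},
\end{equation*}
such that $\chi=\sum_e\chi_e$ equals $1$ for $\frac12\le|\xi|\le3$. We put $S_\mu=\chi(D/\mu)$.

\subsection{Constant coefficients}

We shall use the uniform Sobolev inequality of Kenig, Ruiz and Sogge \cite{KRS}: with $C$ depending only on $n$,
\begin{equation}\label{eq:KRS}
  \|v\|_{L^{2^*}}\le C\|(\Delta+\alpha\cdot\nabla+\beta)v\|_{L^{2_*}},
  \qquad \alpha\in\mathbb C^n,\ \beta\in\mathbb C,\ v\in C_c^\infty .
\end{equation}
By truncation it extends to $v\in H^\infty$.

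\begin{lemma}\label{lem:free}
Let $P=-\Delta+2\zeta\cdot\nabla-z$, where either $\zeta=0$ and $|z|=\mu^2$, or $\zeta\in\R^n$, $|\zeta|\le\mu$ and $z=\mu^2$. Then, with constants depending only on $n$:
\\
(i) $\|u\|_{Y_\mu}\lesssim\|Pu\|_{X_\mu}$ for $u\in H^1$;
\\
(ii) for each $F\in X_\mu$ there is a solution of $Pw=F$ with $\|w\|_{Y_\mu}\lesssim\|F\|_{X_\mu}$.
\end{lemma}

\begin{proof}
We may take $\mu=1$ and $\zeta=\tau e_n$ with $0\le\tau\le1$. Call $F$ a \emph{Lebesgue atom} if $\|F\|_{L^{2_*}}\le1$, and a \emph{ball atom} if $F=h+\nabla\cdot h'$ with $(h,h')$ supported in a ball $B$ and of $L^2$ norm at most $(1+r_B)^{-1/2}$. Atoms are bounded in $H^{-1}$, and $\|u\|_{Y_1}\simeq\sup|(u,F)|$, the supremum being over all atoms. Let
\begin{equation*}
  q(\xi)=|\xi|^2+2i\tau\xi_n-z',\qquad \Im z'<0,\quad\tfrac12\le|z'|\le2,
\end{equation*}
and let $\Pi$ be the multiplier $\one{\xi_n>0}$, which is bounded on $L^{2_*}$. We claim that
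\begin{equation}\label{eq:atoms}
  |(\Pi q(D)^{-1}F,F')|\lesssim1\quad\text{for all atoms }F,F'.
\end{equation}

For $|\xi|\ge4$ we have $|q|\gtrsim|\xi|^2$, and the $H^{-1}$ bound suffices. Cover $|\xi|\le4$ by a fixed finite partition of unity $\sum\vartheta^2$, with supports of small diameter $\delta=\delta(n)$. The $H^{-1}$ bound also handles the pieces on which $|q|\ge\delta$. On any other piece $|q|\lesssim\delta$, hence $|\xi|\gtrsim1$, and some coordinate satisfies $|\xi_j|\ge c(n)$ on the whole piece. We may assume $\xi_j\ge c(n)$: if $j<n$ we can reflect, and if $j=n$ the piece is otherwise killed by $\Pi$.

The function $k^2=(\xi_j+i\zeta_j)^2-q$ does not depend on $\xi_j$, and on our piece it stays at distance $\gtrsim1$ from $(-\infty,0]$. With $k$ its principal square root,
\begin{equation*}
  q=(\xi_j-a)\,b,\qquad a=k-i\zeta_j,\qquad b=\xi_j+i\zeta_j+k .
\end{equation*}
Here $|b|\ge c(n)$, and $\vartheta b^{\pm1}$ are bounded in $C_c^\infty$. Moreover $\Im k^2$ equals $\Im z'$ if $j=n$ and $\Im z'-2\tau\xi_n$ if $j<n$. Therefore $\Im a<0$ where $\xi_n>0$. Put
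\begin{equation*}
  f=(\vartheta/b)(D)F,\quad f'=\vartheta(D)F',\quad
  v=(D_j-a(D))^{-1}\Pi f,\quad v'=(D_j-\bar a(D))^{-1}\Pi f'.
\end{equation*}
These functions belong to $H^\infty$, and we must bound $(v,f')=(f,v')$. Let $x'$ denote the variables other than $x_j$. Since $\partial_jv=ia(D)v+i\Pi f$ and $\Im a<0$, integration from $x_j=+\infty$ gives
\begin{equation}\label{eq:energy}
  \|v\|_{L^\infty_{x_j}L^2_{x'}}^2\le2\int|\Pi f||v|\,dx .
\end{equation}
If $F$ is a ball atom, then $f$ is bounded in $L^1_{x_j}L^2_{x'}$. So is $\Pi f$, because $\Pi$ acts in $x'$ if $j<n$, while $\Pi f=f$ if $j=n$. If $F$ is a Lebesgue atom, then $\Pi f$ is bounded in $L^{2_*}$, and $v$ is bounded in $L^{2^*}$ by \eqref{eq:KRS}, since $q(D)v=\Pi\vartheta(D)F$. In both cases \eqref{eq:energy} bounds $v$ in $L^\infty_{x_j}L^2_{x'}$. The same statements hold for $f',v'$, by integration from $-\infty$. So we can use the $L^1L^2$, $L^\infty L^2$ duality if one of $F,F'$ is a ball atom, and the $L^{2_*}$, $L^{2^*}$ duality otherwise. This proves \eqref{eq:atoms}.

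Let $p$ be the symbol of $P$. In the first case of the Lemma put $p_\epsilon=p\pm i\epsilon$, with the sign chosen so that $\pm\Im p\ge0$; in the second put $p_\epsilon=p+i\epsilon\operatorname{sgn}\xi_n$. Then $|p|\le|p_\epsilon|$ and $P_\epsilon=p_\epsilon(D):H^1\to H^{-1}$ is invertible. The symbol $1/p_\epsilon$ is the sum of two symbols obtained from $\one{\xi_n>0}/q$ by reflection and conjugation. Thus \eqref{eq:atoms} gives $\|(P_\epsilon^*)^{-1}F'\|_{Y_1}\lesssim1$ for atoms $F'$, and by duality $\|P_\epsilon^{-1}F\|_{Y_1}\lesssim\|F\|_{X_1}$. By dominated convergence, $P_\epsilon^{-1}Pu\to u$ in $H^1$ and $PP_\epsilon^{-1}F\to F$ in $H^{-1}$. The first limit gives (i). The second gives (ii), with $w$ a weak limit point of $P_\epsilon^{-1}F$.
\end{proof}

\subsection{High energies}

For real $\psi$ let $T_\psi=2\nabla\psi\cdot\nabla+\Delta\psi$. This operator is antisymmetric, and satisfies the Morawetz identity
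\begin{equation}\label{eq:mor}
  \Re(-\Delta v,T_\psi v)=2\int\nabla^2\psi(\nabla v,\nabla\bar v)-\frac12\int(\Delta^2\psi)|v|^2 .
\end{equation}
Exponentiating a multiplier to absorb large first order terms is a known device (see \cite{Doi}, \cite{MMT}). The point of the next Lemma is that the constant does not depend on the number, size or position of the balls. This will allow us to absorb the tail of \eqref{eq:A}.

\begin{lemma}\label{lem:high}
Assume \eqref{eq:A} holds with finitely many balls and $\sum c_k\le K$. Then there is $\mu_0$ such that
\begin{equation*}
  \|u\|_{Y_\mu}\le C_K\|(-\Delta+W_A-z)u\|_{X_\mu},\qquad u\in H^1,\quad\mu=|z|^{1/2}\ge\mu_0,
\end{equation*}
where $C_K$ depends only on $n$ and $K$.
\end{lemma}

\begin{proof}
Let $F=(-\Delta+W_A-z)u$. We may assume $\|u\|_{Y_\mu}=1$ and $\phi:=\|F\|_{X_\mu}\le1$, and we must bound $\phi$ from below. Implicit constants depend only on $n$. The symbol $o(1)$ refers to $\mu\to\infty$, at a rate which may depend on the $c_k$ and $B_k$ but not on $u$ or $\arg z$.

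Let $x_k$ be the center of $B_k$, and put
\begin{equation*}
  \rho_k=(r_k^2+|x-x_k|^2)^{\frac12},\qquad\rho=\sum c_k\rho_k,\qquad a=\sum c_kr_k^2\rho_k^{-3}.
\end{equation*}
Then $|A|\le3a$, $\nabla^2\rho\ge a\,\mathrm{Id}$ and $|\nabla\rho|\le K$. Since $|\rho(x)-\rho(x_k)|\le K|x-x_k|$, we have $a\le h(\rho)$, where
\begin{equation*}
  h(t)=\sum c_kr_k^2\big(r_k^2+K^{-2}(t-\rho(x_k))^2\big)^{-\frac32},\qquad\int_\R h\le2K^2 .
\end{equation*}
With $\Lambda=\Lambda(n)$ to be chosen, define
\begin{equation*}
  \psi=G(\rho),\qquad G'(t)=\exp\Big(\Lambda\int_{-\infty}^th\Big),\qquad
  w=aG'(\rho),\qquad\tilde w=a/G'(\rho).
\end{equation*}
Then $G'\ge1$, $|\nabla\psi|\le Ke^{2\Lambda K^2}$, $\partial^\alpha\psi=O(\bra x^{1-|\alpha|})$, and
\begin{equation}\label{eq:hess}
  \nabla^2\psi(\xi,\bar\xi)\ge w\,(|\xi|^2+\Lambda|\nabla\rho\cdot\xi|^2).
\end{equation}

Write $\|g\|_w^2=\mu^{-1}\int w|g|^2$, and set
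\begin{equation*}
  v=S_\mu u,\qquad I=\|\nabla v\|_w,\qquad J=\|\nabla\rho\cdot\nabla v\|_w .
\end{equation*}
Summing over dyadic annuli we get $\mu^{-1}\int\bra x^{-2}|\cD_\mu v|^2\lesssim1$ for $\mu\ge1$. Hence $I,J$ stay bounded as $\mu\to\infty$, and $\mu^{-1}\int\bra x^{-2}|v|^2=o(1)$. For large $\mu$ we have $w(x)\le(1+\mu|x-y|)^4w(y)$, and the same for $\tilde w$. By Young's inequality, a multiplier $m(D/\mu)$ with $m\in C_c^\infty$ is then bounded for $\|\cdot\|_w$ and $\|\cdot\|_{\tilde w}$, with a bound depending only on $m$. In particular $\mu\|v\|_w\lesssim I$. Since $-\Delta-z$ is elliptic on the support of $1-S_\mu$, \eqref{eq:Hm1} and \eqref{eq:form} give $\|\cD_\mu(u-v)\|_{L^2}\lesssim1+K$. Therefore
\begin{equation}\label{eq:uw}
  \|\cD_\mu u\|_w\lesssim I+o(1).
\end{equation}

We pair the equation $-\Delta v=zv+S_\mu F-S_\mu W_Au$ with $\mu^{-1}T_\psi v$ and take real parts. By \eqref{eq:mor} and \eqref{eq:hess}, the left side is at least $2I^2+2\Lambda J^2-o(1)$. As $W_A$ is symmetric, $|\Im z|\|u\|_{L^2}^2\le\phi$. Since $(v,T_\psi v)=2i\Im(v,\nabla\psi\cdot\nabla v)$, the first term on the right is at most $C_K\phi$. So is the second, because $\|S_\mu T_\psi v\|_{Y_\mu}\le C_K\mu$ for large $\mu$. For the third we use
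\begin{equation}\label{eq:WA}
  |(W_Au,g)|\le\mu^{-1}\int|A||\cD_\mu u||\cD_\mu g|
\end{equation}
and $|A|\le3(w\tilde w)^{1/2}$. Together with $\tilde wG'(\rho)^2=w$, these give
\begin{equation*}
  \mu^{-1}|(W_Au,S_\mu T_\psi v)|\lesssim\|\cD_\mu u\|_w\|T_\psi v\|_{\tilde w}\lesssim IJ+o(1).
\end{equation*}
We have proved
\begin{equation*}
  2I^2+2\Lambda J^2\le C_1IJ+C_K\phi+o(1),
\end{equation*}
with $C_1$ depending only on $n$, and not on $\Lambda$. The choice $\Lambda=C_1^2$ yields $I^2\le C_K\phi+o(1)$.

Once $\mu r_k\ge1$ for all $k$, we have $\mu^{-1}\int|A||\cD_\mu g|^2\le2K\|g\|_{Y_\mu}^2$. Thus \eqref{eq:WA} gives $\|W_Au\|_{X_\mu}\lesssim K^{1/2}\|\cD_\mu u\|_w$. By Lemma \ref{lem:free} and \eqref{eq:uw},
\begin{equation*}
  1\lesssim\phi+\|W_Au\|_{X_\mu}\le C_K\phi^{1/2}+o(1),
\end{equation*}
which is the required lower bound.
\end{proof}

\subsection{Positive energies}

We next exclude positive resonances and eigenvalues. By scaling it is enough to consider the energy $1$. The first step is a version of Agmon's classical decay lemma (compare \cite{IS}).

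\begin{lemma}\label{lem:decay}
Let $u\in Y_1$, $F=-Wu$, and let $z_k^\pm\to1$ with $\pm\Im z_k^\pm>0$. Assume that $R_0(z_k^\pm)F\to u$ as distributions, for both signs. Then $\|u\|_{Y_1(|x|>R)}=O(R^{-N})$ for every $N$.
\end{lemma}

\begin{proof}
Call this quantity $T(R)$, and let $R$ be large. Split $F=F'+F''$ by a smooth cutoff, with $F'$ supported in $|x|\le R/5$ and $F''$ in $|x|\ge R/10$. Then $F'$ is bounded in $H^{-1}$, and $\|F''\|_{X_1}=o(1)T(R/10)$ by \eqref{eq:form} and \eqref{eq:small}. By Lemma \ref{lem:free}, the contribution of $F''$ to each of the functions
\begin{equation}\label{eq:pieces}
  (1-\chi(D))R_0(z_k^\pm)F,\qquad\chi_e(D)R_0(z_k^\pm)F
\end{equation}
has $Y_1$ norm $o(1)T(R/10)$, uniformly in $k$.

Away from the origin, the kernel of $(1-\chi(D))R_0(z_k^\pm)$ decays rapidly with all its derivatives, uniformly for large $k$. The kernel of $\chi_e(D)R_0(z_k^\pm)$ is
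\begin{equation*}
  \pm i(2\pi)^{-n}\int_0^\infty e^{\pm itz_k^\pm}\int e^{i(x\cdot\xi\mp t|\xi|^2)}\chi_e(\xi)\,d\xi\,dt .
\end{equation*}
On the support of $\chi_e$ we have $\xi\cdot e\ge|\xi|/\sqrt5$. Hence $|x\mp2t\xi|\gtrsim|x|+t$ in the cone $\pm x\cdot e\le|x|/3$, and integration by parts in $\xi$ gives the same rapid decay there. If $|x|>R$, $\pm x\cdot e\le0$ and $|y|\le R/4$, then $x-y$ lies in this cone. So $\chi_e(D)R_0(z_k^\pm)F'$ and its gradient are $O(|x|^{-N})$ on $\{|x|>R,\ \pm x\cdot e\le0\}$.

The functions \eqref{eq:pieces} converge weakly to $(1-\chi(D))u$ and $\chi_e(D)u$, for both signs. Using the appropriate sign in each of the half spaces $\pm x\cdot e\le0$, we obtain
\begin{equation*}
  T(R)\le o(1)\,T(R/10)+C_NR^{-N}.
\end{equation*}
Since $T$ is bounded, the claim follows by iteration.
\end{proof}

The second step is a Carleman estimate. Its proof follows the scheme of Koch and Tataru \cite{KT06}, in which an $L^2$ estimate is upgraded by local parametrices. For $\tau\ge1$ and $r=|x|$ let
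\begin{equation*}
  \varphi(r)=2\tau^2\log(1+\sqrt r/\tau).
\end{equation*}

\begin{lemma}\label{lem:carl}
There are $R_0,\tau_0,C$ such that, for $\tau\ge\tau_0$ and all $u\in D(H)$ with compact support in $|x|>R_0$,
\begin{equation}\label{eq:carl}
  \||x|^{-1}e^\varphi u\|_{L^2}\le C\|e^\varphi(H-1)u\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
All constants will be independent of $\tau$, and $\|\cdot\|$ is the $L^2$ norm. For $r\ge1$ define
\begin{equation*}
  m=r\varphi'=\frac{\tau^2\sqrt r}{\tau+\sqrt r},\quad
  \theta=\frac{rm'}m=\frac{\tau}{2(\tau+\sqrt r)},\quad
  L=\frac r{\sqrt m},\quad\mu=(1+\varphi'^2)^{\frac12}.
\end{equation*}
Then $m\ge\tau/2$, $|L'|\le m^{-1/2}$, $\mu L\ge\varphi'L=m^{1/2}$, and
\begin{equation*}
  \varphi'/r=L^{-2},\qquad\varphi''=(\theta-1)L^{-2},\qquad|\Delta^2\varphi|+|\Delta L^{-2}|\lesssim L^{-4}.
\end{equation*}
Moreover $4(1+\theta\varphi'^2)\ge\mu^2$, because $\theta\ge\frac14$ for $r\le\tau^2$ and $\varphi'\le1$ for $r\ge\tau^2$.

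\emph{Step 1: the $L^2$ estimate.} Write $P_\varphi=e^\varphi(-\Delta-1)e^{-\varphi}=M+T_\varphi$, with $M=-\Delta-\mu^2$. Let $v\in H^2$ have compact support in $r>1$. By \eqref{eq:mor},
\begin{equation*}
  2\Re(Mv,T_\varphi v)\ge4\int L^{-2}\big(|\nabla v|^2-2|\partial_rv|^2+(\theta-1)\varphi'^2|v|^2\big)-C\|L^{-2}v\|^2 .
\end{equation*}
We insert the relations
\begin{gather}
  \|L^{-1}\nabla v\|^2=\Re(Mv,L^{-2}v)+\int\big(\mu^2L^{-2}+\tfrac12\Delta L^{-2}\big)|v|^2,\label{eq:grad}\\
  8L^{-2}|\partial_rv|^2\le4m^{-1}\big(|T_\varphi v|^2+|\Delta\varphi|^2|v|^2\big).\notag
\end{gather}
For large $\tau$ this gives
\begin{equation*}
  \|P_\varphi v\|^2\ge\tfrac12\|Mv\|^2+4\int L^{-2}(1+\theta\varphi'^2)|v|^2-C\|L^{-2}v\|^2 .
\end{equation*}
The middle term is at least $\|\mu L^{-1}v\|^2$, and it absorbs the last one since $\mu L\ge(\tau/2)^{1/2}$. Using \eqref{eq:grad} again, we get
\begin{equation}\label{eq:L2carl}
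  \|L^{-1}\cD_\mu v\|\lesssim\|P_\varphi v\| .
\end{equation}

\emph{Step 2: local parametrices.} The function $L$ is slowly varying. Hence (see \cite[Section 1.4]{Hormander}) there are balls $B_j=B(x_j,L_j)$, $L_j=L(x_j)$, whose doubles $2B_j$ lie in $r>1$ and have bounded overlap, and functions $\eta_j\in C_c^\infty(B_j)$ with $\sum\eta_j=1$ on $r\ge2$ and $|\partial^\alpha\eta_j|\lesssim L_j^{-|\alpha|}$. Let $\tilde\eta_j\in C_c^\infty(2B_j)$ satisfy the same bounds and equal $1$ on $B_j$. Put $\mu_j=\mu(x_j)$, and let $\ell_j$ be the first order Taylor polynomial of $\varphi$ at $x_j$. On $2B_j$ we have $L\simeq L_j$, $\mu\simeq\mu_j$ and
\begin{equation*}
  |\varphi-\ell_j|+L_j|\nabla(\varphi-\ell_j)|\lesssim1 .
\end{equation*}
So multiplication by $\tilde\eta_je^{\pm(\varphi-\ell_j)}$ is bounded on $X_{\mu_j}$ and $Y_{\mu_j}$. Lemma \ref{lem:free} applies to $P_{\ell_j}=-\Delta+2\nabla\ell_j\cdot\nabla-\mu_j^2$. Define
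\begin{equation*}
  \|v\|_{\mathcal Y}^2=\sum\frac{\mu_j}{L_j}\|\eta_jv\|_{Y_{\mu_j}}^2,\qquad
  \|F\|_{\mathcal X}^2=\sum\frac{\mu_j}{L_j}\|\eta_jF\|_{X_{\mu_j}}^2 .
\end{equation*}

Let $v\in H^1$ have compact support in $r>2$, and put $F=P_\varphi v$. For the finitely many $j$ with $\eta_jF\ne0$, solve $P_{\ell_j}w_j=e^{\ell_j-\varphi}\eta_jF$ by Lemma \ref{lem:free}(ii), and set $v_j=\tilde\eta_je^{\varphi-\ell_j}w_j$. Then $P_\varphi v_j=\eta_jF+h_j$ with $h_j=e^{\varphi-\ell_j}[P_{\ell_j},\tilde\eta_j]w_j$, and
\begin{equation*}
  \|h_j\|+\|L^{-1}\cD_\mu v_j\|\lesssim L_j^{-1}\|\cD_{\mu_j}w_j\|_{L^2(2B_j)}
  \lesssim(\mu_j/L_j)^{\frac12}\|\eta_jF\|_{X_{\mu_j}} .
\end{equation*}
Since $P_\varphi(v-\sum v_j)=-\sum h_j\in L^2$, we can apply \eqref{eq:L2carl} to $v-\sum v_j$. By bounded overlap we obtain $\|L^{-1}\cD_\mu v\|\lesssim\|F\|_{\mathcal X}$. Next, Lemma \ref{lem:free}(i) applied to $e^{\ell_j-\varphi}\eta_jv$, with \eqref{eq:ball} for the commutator $[P_\varphi,\eta_j]v$, gives
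\begin{equation*}
  \|\eta_jv\|_{Y_{\mu_j}}\lesssim\|\eta_jF\|_{X_{\mu_j}}+(L_j/\mu_j)^{\frac12}\|L^{-1}\cD_\mu v\|_{L^2(B_j)} .
\end{equation*}
Summing, we conclude that $\|v\|_{\mathcal Y}\lesssim\|P_\varphi v\|_{\mathcal X}$.

\emph{Step 3: the potentials.} Let $v=e^\varphi u$. We have $e^\varphi We^{-\varphi}=W-2iA\cdot\nabla\varphi$, and $|\nabla\varphi|\lesssim\mu_j$ on $B_j$. Thus \eqref{eq:form} gives
\begin{equation*}
  \|\eta_je^\varphi Wu\|_{X_{\mu_j}}\lesssim\kappa(\{|x|>R_0\})\sum_{i:\,B_i\cap B_j\ne\emptyset}\|\eta_iv\|_{Y_{\mu_i}} .
\end{equation*}
For large $R_0$ this term is absorbed, by \eqref{eq:small}, and $\|v\|_{\mathcal Y}\lesssim\|e^\varphi(H-1)u\|_{\mathcal X}$. Finally $\|r^{-1}v\|\le\|\mu L^{-1}v\|\lesssim\|v\|_{\mathcal Y}$ and $\|F\|_{\mathcal X}\lesssim\|F\|$, by \eqref{eq:ball}.
\end{proof}

\begin{lemma}\label{lem:noeig}
If $u\in Y_1$ solves $Hu=u$ and $\|u\|_{Y_1(|x|>R)}=O(R^{-N})$ for every $N$, then $u=0$.
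\end{lemma}

\begin{proof}
Let $R_1=R_0+2$. We apply \eqref{eq:carl} to $\eta u$, where the cutoff $\eta$ equals $1$ for $R_1\le|x|\le R$. The commutator
\begin{equation*}
  [H,\eta]u=-2\nabla\eta\cdot\nabla u-(\Delta\eta)u+2i(A\cdot\nabla\eta)u
\end{equation*}
is in $L^2$, since $A\in L^n$ and $u\in L^{2^*}$. As $e^\varphi$ grows polynomially, we can let $R\to\infty$ and obtain
\begin{equation*}
  \||x|^{-1}e^{\varphi-\varphi(R_1)}u\|_{L^2(|x|>R_1)}\le C
\end{equation*}
uniformly in $\tau$. But $\varphi/\tau\to2\sqrt r$ as $\tau\to\infty$, so $u=0$ for $|x|>R_1$.

We finish with linear weights, as in \cite{KRS}. Suppose $u\neq0$, and let $x_0$ be a point of its support with $|x_0|$ maximal. On the support, $\ell(x)=2\tau x_0\cdot(x-x_0)$ satisfies $\ell\le-\tau|x-x_0|^2$. Put $v=e^\ell u\in H^1$, $\mu=\bra{\nabla\ell}$ and $B=B(x_0,\epsilon)$. Since $P_\ell v=-e^\ell We^{-\ell}v$, Lemma \ref{lem:free} and \eqref{eq:form} give
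\begin{equation*}
  \|v\|_{Y_\mu}\lesssim\kappa(B)\|v\|_{Y_\mu}+\kappa(\R^n)\,\mu e^{-\tau\epsilon^2}\|u\|_{H^1}.
\end{equation*}
For small $\epsilon$ the first term is absorbed, so $\|e^\ell u\|_{L^{2^*}}$ decays exponentially as $\tau\to\infty$. This forces $u$ to vanish near $x_0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{the:res}}

Fix a representation \eqref{eq:A}, let $K=\sum c_k$, and use \eqref{eq:split}. By \eqref{eq:ball} and \eqref{eq:form}, the norm of $W-W_{A'}:Y_\mu\to X_\mu$ is at most $C\epsilon+O(\mu^{-1})$. The constant $C_K$ given by Lemma \ref{lem:high} for $A'$ does not depend on $\epsilon$. Choosing first $\epsilon$ small and then $\mu$ large, we obtain \eqref{eq:res} for large $|z|$.

For bounded $z$ we use the following compactness property: if $\mu_k$ and $\|v_k\|_{Y_{\mu_k}}$ are bounded and $v_k\rightharpoonup0$ in $H^1_{loc}$, then
\begin{equation}\label{eq:comp}
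  \|Wv_k\|_{X_{\mu_k}}\to0 .
\end{equation}
By \eqref{eq:split} it is enough to check this for bounded $A,Q$ supported in a ball $B$. In that case Rellich's theorem gives $|(Wv_k,g)|\le o(1)\|g\|_{H^1(B)}\lesssim o(1)\|g\|_{Y_{\mu_k}}$.

Suppose \eqref{eq:res} is false. Then there are nonreal $z_k\to z$ and $u_k\in H^1$ such that, with $\mu_k=|z_k|^{1/2}$,
\begin{equation*}
  \|u_k\|_{Y_{\mu_k}}=1,\qquad\|(H-z_k)u_k\|_{X_{\mu_k}}\to0,\qquad u_k\rightharpoonup u\ \text{ in }H^1_{loc}.
\end{equation*}
The limit belongs to $L^{2^*}$ and solves $(H-z)u=0$. It suffices to prove that $u=0$, for then Lemma \ref{lem:free} and \eqref{eq:comp} give $\|u_k\|_{Y_{\mu_k}}\to0$, which is absurd.

If $z=0$, then $\|\nabla u\|_{L^2(B)}\le1$ for every ball, so $u\in\dot H^1$ and $u=0$ by \eqref{eq:reg}. If $z\notin[0,\infty)$, then $u\in Y_1$ and $(-\Delta-z)u=-Wu\in H^{-1}$. Hence $u\in H^1$, and $u=0$ because $H\ge0$.

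If $z>0$, we rescale to $z=1$. By \eqref{eq:comp} applied to $u_k-u$, the functions $F_k=(-\Delta-z_k)u_k$ converge in $X_1$ to $F=-Wu$. Thus $R_0(z_k)F\to u$ as distributions. Since $W$ is symmetric,
\begin{equation*}
  \Im(R_0(z_k)F_k,F_k)=\Im(u_k,(H-z_k)u_k)\to0 .
\end{equation*}
The forms $\Im R_0(z_k)$ are semidefinite and uniformly bounded on $X_1$. By the Cauchy--Schwarz inequality, $(R_0(z_k)-R_0(\bar z_k))F_k\to0$ as distributions, so that also $R_0(\bar z_k)F\to u$. Lemmas \ref{lem:decay} and \ref{lem:noeig} now give $u=0$. \qed

\section{Kato smoothing and transference}\label{sec:kato}

In this section $H\ge0$ and zero is regular. We localize in the energy, that is in the time frequency, which is preserved by multiplication by $A$. The idea of trading space derivatives for time derivatives in this problem is due to Goldberg \cite{Goldberg}.

\begin{theorem}\label{the:transf}
Let $\mu>0$ and $f=\one{[\mu^2,4\mu^2)}(H)f$. The following hold with constants depending only on $H$.
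\\
(i) $\|\nabla(1-S_\mu)e^{-isH}f\|_{L^2_sL^2_x}\lesssim\|f\|_{L^2}$.
\\
(ii) Let $2\le p,q\le\infty$, and let $m(t,\sigma)$ be a bounded Borel function such that
\begin{equation}\label{eq:freem}
  \|m(t,-\Delta)g\|_{L^pL^q}\le M\|g\|_{L^2}
  \quad\text{whenever }\operatorname{supp}\hat g\subset\{\mu\le|\xi|\le2\mu\}.
\end{equation}
Then $\|S_\mu m(t,H)f\|_{L^pL^q}\lesssim M\|f\|_{L^2}$.
\end{theorem}

We shall represent the perturbed wave, on each hyperplane $x_1=y$, as a free wave with data depending on $y$. A space variable is used as the evolution variable also in \cite{IK}. The dependence on $y$ is handled by the next Lemma, whose proof is the dyadic argument of Christ and Kiselev \cite{CK}, in the form used for functions of bounded $p$-variation in \cite{KT05}. Let $\mathcal H$ be the space of $g\in L^2$ with $\hat g$ supported in $1\le|\xi|\le2$.

\begin{lemma}\label{lem:CK}
Let $\theta:\R\to(0,1)$ be an increasing homeomorphism and $\alpha>\frac12$. Assume that $g_y\in\mathcal H$ satisfy
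\begin{equation*}
  \|g_y\|_{L^2}\le1,\qquad\|g_y-g_{y'}\|_{L^2}\le|\theta(y)-\theta(y')|^\alpha,\qquad y,y'\in\R.
\end{equation*}
If \eqref{eq:freem} holds with $\mu=1$ and $p,q\ge2$, then the function $(m(t,-\Delta)g_{x_1})(x)$ has $L^pL^q$ norm at most $C_\alpha M$.
\end{lemma}

\begin{proof}
For $l\ge0$ divide $\R$ into $2^l$ intervals $I$ with $|\theta(I)|=2^{-l}$. Choose $y_I\in I$ and put $g^l_y=g_{y_I}$ for $y\in I$. On each interval of generation $l\ge1$, the difference $g^l_y-g^{l-1}_y$ is a fixed element $h_I\in\mathcal H$ of norm at most $2^{-(l-1)\alpha}$. The slabs $x_1\in I$ are disjoint and $p,q\ge2$, so
\begin{equation*}
  \Big\|\sum_I\one I(x_1)m(t,-\Delta)h_I\Big\|_{L^pL^q}
  \le\Big(\sum_I\|m(t,-\Delta)h_I\|_{L^pL^q}^2\Big)^{\frac12}\le M2^{\frac l2-(l-1)\alpha}.
\end{equation*}
This is summable in $l$. Since $g^l_y\to g_y$ in $\mathcal H$, the corresponding functions of $(t,x)$ converge pointwise, and the claim follows.
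\end{proof}

\begin{proof}[Proof of Theorem \ref{the:transf}]
A dilation preserves $\|A\|_{\cA}$, $\|Q\|_{L^{n/2}}$ and the constant in \eqref{eq:res}. So we may take $\mu=1$, and also $\|f\|_{L^2}=1$. Let $U(s)=e^{-isH}f$, so that $(i\partial_s+\Delta)U=WU$. We use Fourier variables $(\sigma,\xi)$ corresponding to the waves $e^{i(x\cdot\xi-s\sigma)}$. The $\sigma$-spectrum of $U$ lies in $[1,4]$.

\emph{Step 1: smoothing.} Let $T:H^1\to L^2$ satisfy $\|Tu\|_{L^2}\lesssim\|u\|_{Y_1}$. If $I\subset[1,4]$ is an interval with center $\sigma_I$ and $z=\sigma_I+i|I|$, then $\one I(H)\le2|I|\Im R(z)$. Hence \eqref{eq:res} gives $\|T\one I(H)\|^2\lesssim|I|$. Kato's theorem (\cite{Kato}, \cite[Theorem XIII.25]{ReedSimon}) states that, for a bounded operator $T_0$,
\begin{equation*}
  \int\|T_0e^{-isH}f\|^2ds\le2\pi\sup_I|I|^{-1}\|T_0\one I(H)\|^2\,\|f\|^2 .
\end{equation*}
With $T_0=T\one{[1,4)}(H)$ we get $\|TU\|_{L^2L^2}\lesssim1$. In particular, for every ball $B$,
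\begin{equation}\label{eq:smooth}
  \|\cD_1U\|_{L^2(\R\times B)}\lesssim(1+r_B)^{\frac12},\qquad\||Q|^{\frac12}U\|_{L^2L^2}\lesssim1 .
\end{equation}
Split $A=A_1+A_2$, where $|A_1|$ is bounded by the terms of \eqref{eq:A} with $r_k\ge1$ and $|A_2|$ by the others. Then $WU=F_1+F_2$, with $F_1=W_{A_1}U$ and $F_2=(W_{A_2}+Q)U$. By \eqref{eq:smooth} and H\"older's inequality on each ball, $F_j=h_j+\nabla\cdot h_j'$ where
\begin{equation}\label{eq:source}
  \|(h_1,h_1')\|_{L^1_{x_1}L^2_{s,x'}\cap L^2_{s,x}}\lesssim1,\qquad
  \|(h_2,h_2')\|_{L^{2_*}_xL^2_s}+\|h_2'\|_{L^2_{s,x}}\lesssim1,
\end{equation}
in any orthonormal coordinates $x=(x_1,x')$. For the last term we have used Kato's estimate with $T=r_k^{-1}\one{B_k}$, which is admissible by \eqref{eq:ball}. By Minkowski's inequality and Sobolev embedding, \eqref{eq:source} implies $\|WU\|_{L^2_sH^{-1}}\lesssim1$. Since $||\xi|^2-\sigma|\gtrsim\bra\xi^2$ for $\sigma\in[1,4]$ and $\xi\in\operatorname{supp}(1-\chi)$, this proves (i).

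\emph{Step 2: an evolution in $x_1$.} To prove (ii) it is enough to consider one piece $\chi_e$, and we choose coordinates with $e=e_1$. Let $k=(\sigma-|\xi'|^2)^{1/2}$, so that
\begin{equation*}
  \sigma-|\xi|^2=-(\xi_1+k)(\xi_1-k).
\end{equation*}
On $\Sigma=[1,4]\times\{|\xi'|\le\frac12\}$ we have $k\simeq1$. Choose $\beta\in C_c^\infty(\frac12,5)$ equal to $1$ near $[1,4]$. The symbol $-\beta(\sigma)\chi_e(\xi)/(\xi_1+k)$ belongs to $C_c^\infty(\R^{1+n})$. Applying it to $F_1,F_2$, we obtain functions $G_1,G_2\in L^2_{s,x}$, with $(\sigma,\xi')$-spectrum in $\Sigma$, such that
\begin{equation*}
  \|G_1\|_{L^1_{x_1}L^2_{s,x'}}+\|G_2\|_{L^{2_*}_xL^2_s}\lesssim1 .
\end{equation*}
Let $\tilde G(x_1;\sigma,\xi')$ be the Fourier transform of $G_1+G_2$ in $(s,x')$, and put
\begin{equation*}
  \gamma_y(\sigma,\xi')=i\int_0^ye^{-ikx_1}\tilde G(x_1;\sigma,\xi')\,dx_1 .
\end{equation*}
For $I=[y',y]$ we claim that
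\begin{equation}\label{eq:incr}
  \|\gamma_y-\gamma_{y'}\|_{L^2(\Sigma)}\lesssim
  \|\one I(x_1)G_1\|_{L^1_{x_1}L^2_{s,x'}}+\|\one I(x_1)G_2\|_{L^{2_*}_xL^2_s}.
\end{equation}
For $G_1$ this is Minkowski's inequality. The contribution of $G_2$ is $i$ times the space-time Fourier transform of $\one I(x_1)G_2$ at the point $(\sigma,k,\xi')$, and $(k,\xi')$ lies on the sphere of radius $\sqrt\sigma\in[1,2]$. By the Stein--Tomas theorem, Fourier restriction to such a sphere is bounded from $L^r(\R^n)$ to $L^2$ for $1\le r\le\frac{2(n+1)}{n+3}$, in particular for $r=2_*$. We apply this for each $\sigma$. Then \eqref{eq:incr} follows from $\|\cdot\|_{L^2_\sigma L^{2_*}_x}\le\|\cdot\|_{L^{2_*}_xL^2_\sigma}$ and Plancherel's theorem.

Now let
\begin{equation*}
  \theta(y)=c\int_{-\infty}^y\Big(\|G_1(x_1)\|_{L^2_{s,x'}}+\|G_2(x_1)\|^{2_*}_{L^{2_*}_{x'}L^2_s}+e^{-x_1^2}\Big)dx_1,
\end{equation*}
where $c\simeq1$ is such that $\theta(+\infty)=1$. Define $g_y\in\mathcal H$ by $\hat g_y(\xi)=2\xi_1\one{\xi_1>0}\gamma_y(|\xi|^2,\xi')$. Then $g_0=0$, and \eqref{eq:incr} gives
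\begin{equation}\label{eq:holder}
  \|g_y-g_{y'}\|_{L^2}\lesssim|\theta(y)-\theta(y')|^{\frac12+\frac1n}.
\end{equation}

\emph{Step 3: the representation.} Let $U'(s,x)=(e^{is\Delta}g_{x_1})(x)$. The change of variables $\sigma=|\xi|^2$ shows that the Fourier transform of $U'$ in $(s,x')$ is $w=e^{ikx_1}\gamma_{x_1}$. We have $(D_1-k)w=\tilde G$, and applying $-(D_1+k)$ we find
\begin{equation*}
  (i\partial_s+\Delta)U'=\chi_e(D)WU .
\end{equation*}
Thus $\chi_e(D)U-U'$ solves the free Schr\"odinger equation, and its $\sigma$-spectrum lies in $[1,4]$. Its $L^\infty L^2$ norm is $\lesssim1$, by \eqref{eq:holder} and Lemma \ref{lem:CK} with $(p,q)=(\infty,2)$. It is therefore equal to $e^{is\Delta}g$ for some $g\in\mathcal H$ with $\|g\|_{L^2}\lesssim1$. Setting $f_y=g+g_y$, we have by continuity
\begin{equation*}
  (\chi_e(D)e^{-isH}f)(x)=(e^{is\Delta}f_{x_1})(x)\qquad\text{for all }s,x .
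\end{equation*}
For fixed $x$, both sides are Fourier transforms of finite complex spectral measures, which must coincide. Integrating $m(t,\cdot)$ against these measures gives
\begin{equation*}
  (\chi_e(D)m(t,H)f)(x)=(m(t,-\Delta)f_{x_1})(x).
\end{equation*}
A second application of Lemma \ref{lem:CK} proves (ii).
\end{proof}

\section{Applications}\label{sec:appl}

\subsection{Wave, Klein--Gordon and Schr\"odinger equations}

We treat the three flows $e^{it\omega(\sqrt H)}$ together, according to the table
\begin{equation*}
\begin{array}{llll}
  \text{wave:}&\omega(\lambda)=\lambda,&b(\lambda)=\lambda,&\theta=0;\\
  \text{Klein--Gordon:}&\omega(\lambda)=\bra\lambda,&b(\lambda)=\bra\lambda,&0\le\theta\le1;\\
  \text{Schr\"odinger:}&\omega(\lambda)=\lambda^2,&b(\lambda)=1,&\theta=1.
\end{array}
\end{equation*}
A pair $(p,q)$ is \emph{admissible} if $2\le p\le\infty$, $2\le q<\infty$ and
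\begin{equation*}
  \tfrac2p=(n-1+\theta)d,\qquad d:=\tfrac12-\tfrac1q .
\end{equation*}

\begin{theorem}\label{the:flows}
Let $n\ge3$, $A\in\cA$, $V\in L^{n/2}$, and assume that $H\ge0$ and zero is regular. Then, in each of the three cases and for all admissible pairs,
\begin{equation}\label{eq:flows}
  \|b(|D|)^{\frac1q-\frac1p}e^{it\omega(\sqrt H)}f\|_{L^pL^q}\lesssim\|b(|D|)^{\frac12}f\|_{L^2}.
\end{equation}
In the wave case \eqref{eq:str2} holds as well.
\end{theorem}

\begin{proof}
For $H=-\Delta$, \eqref{eq:flows} is the classical Strichartz estimate; see \cite{KeelTao}, and also \cite{MNO} for the Klein--Gordon case.

The operator $W:\dot H^1\to\dot H^{-1}$ is compact, by \eqref{eq:split} and Rellich's theorem. So $H\ge0$ and \eqref{eq:reg} imply $\|H^{1/2}f\|_{L^2}\simeq\|\nabla f\|_{L^2}$. By interpolation and duality,
\begin{equation}\label{eq:equiv}
  \|b(\sqrt H)^{\frac12}f\|_{L^2}\simeq\|b(|D|)^{\frac12}f\|_{L^2},\qquad
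  \|H^{-\frac14}g\|_{L^2}\simeq\|g\|_{\dot H^{-1/2}} .
\end{equation}
In particular \eqref{eq:str2} follows from \eqref{eq:flows} with $f=H^{-1/2}g$.

By density we may assume that $f$ is a finite sum of the pieces $f_\mu=\one{[\mu^2,4\mu^2)}(H)f$, $\mu\in2^{\mathbb Z}$. We normalize $\sum b(\mu)\|f_\mu\|_{L^2}^2=1$ and write $e^{it\omega(\sqrt H)}f=u'+u''$, where
\begin{equation*}
  u'=\sum S_\mu e^{it\omega(\sqrt H)}f_\mu,\qquad u''=\sum(1-S_\mu)e^{it\omega(\sqrt H)}f_\mu .
\end{equation*}
The Littlewood--Paley inequality, Theorem \ref{the:transf}(ii) and the free estimate give
\begin{equation}\label{eq:uprime}
  \|b(|D|)^{\frac1q-\frac1p}u'\|_{L^pL^q}^2\lesssim
  \sum b(\mu)^{\frac2q-\frac2p}\|S_\mu e^{it\omega(\sqrt H)}f_\mu\|_{L^pL^q}^2\lesssim1 .
\end{equation}

The terms of $u''$ are not separated in the space frequency, but they are in the time frequency. By Theorem \ref{the:transf}(i), the vector measure $\nabla(1-S_\mu)dE_H(\sigma)f_\mu$ has a density $\Psi_\mu$, supported in $[\mu^2,4\mu^2]$, with $\|\Psi_\mu\|_{L^2_\sigma L^2_x}\lesssim\|f_\mu\|_{L^2}$. Thus
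\begin{equation*}
  \nabla u''(t)=\int e^{it\omega(\sqrt\sigma)}\sum\Psi_\mu(\sigma)\,d\sigma,
  \qquad\text{where}\quad\frac d{d\sigma}\omega(\sqrt\sigma)\simeq\frac1{b(\sqrt\sigma)} .
\end{equation*}
By Plancherel's theorem, $\|\nabla u''\|_{L^2L^2}\lesssim1$. We also have $\|b(|D|)^{1/2}u''\|_{L^\infty L^2}\lesssim1$, since this holds for $u'+u''$ by \eqref{eq:equiv} and for $u'$ by \eqref{eq:uprime}. H\"older's inequality then gives
\begin{equation*}
  \||D|^{\frac2p}b(|D|)^{\frac12-\frac1p}u''\|_{L^pL^2}\lesssim1 .
\end{equation*}
Finally $nd-\frac2p=(1-\theta)d$, and $\lambda^{1-\theta}\le b(\lambda)$ in all three cases. Hence
\begin{equation*}
  \lambda^{nd}\,b(\lambda)^{\frac1q-\frac1p}\le\lambda^{\frac2p}\,b(\lambda)^{\frac12-\frac1p},
\end{equation*}
and the embedding $\dot H^{nd}\subset L^q$ proves \eqref{eq:flows} for $u''$.
\end{proof}

\subsection{Necessity of the spectral condition}

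\begin{proof}[End of the proof of Theorem \ref{the:main}]
Only the converse statement remains. Let $u\in\dot H^1$ be a nonzero solution of $Hu=0$, and put $N(R)=\int_{|x|<R}|x|^{-1}|u|^2$. Kato's inequality gives $-\Delta|u|\le|V||u|$, so that
\begin{equation}\label{eq:katoineq}
  |u|\le(-\Delta)^{-1}(|V||u|).
\end{equation}
Fix $\frac n{n-2}<r<\infty$. Write $|V|=V_1+V_2$ with $V_j\ge0$, where $V_2$ is bounded with compact support, and $V_1$ is so small in $L^{n/2}$ that $\Gamma=(-\Delta)^{-1}V_1$ has norm at most $\frac12$ on $L^r$ and on $L^{2^*}$. Iterating \eqref{eq:katoineq} we get $|u|\le\sum_j\Gamma^j(-\Delta)^{-1}(V_2|u|)\in L^r$. Since $\frac{2n}{n-1}\ge\frac n{n-2}$, we may take $r$ slightly above $\frac{2n}{n-1}$. H\"older's inequality then yields
\begin{equation}\label{eq:slow}
  N(R)=O(R^\epsilon)\quad\text{as }R\to\infty,\quad\text{for every }\epsilon>0 .
\end{equation}

Now assume \eqref{eq:str2} for $(p,q)=(\infty,2)$. From
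\begin{equation*}
  (H+R^{-2})^{-1}=\int_0^\infty e^{-t/R}\sin(t\sqrt H)H^{-\frac12}dt
\end{equation*}
we deduce $((H+R^{-2})^{-1}g,g)\lesssim R\|g\|_{\dot H^{-1/2}}^2$. By duality and Hardy's inequality,
\begin{equation*}
  \int|x|^{-1}|v|^2\lesssim\|v\|_{\dot H^{1/2}}^2\lesssim R\,(Hv,v)+R^{-1}\|v\|_{L^2}^2,\qquad v\in H^1 .
\end{equation*}
Take $v=\eta u$, where the real cutoff $\eta$ equals $1$ for $|x|\le R$, vanishes for $|x|\ge2R$, and $|\nabla\eta|\lesssim R^{-1}$. Then $(Hv,v)=\int|\nabla\eta|^2|u|^2$. Hence, for $0<\delta<1$,
\begin{equation*}
  N(\delta R)\le\frac CR\int_{|x|<2R}|u|^2\le C\delta N(\delta R)+2C\big(N(2R)-N(\delta R)\big).
\end{equation*}
If $C\delta\le\frac12$, this gives $N(2R)\ge(1+\frac1{4C})N(\delta R)$ for all $R$. So $N$ grows at least like a positive power of $R$, contradicting \eqref{eq:slow}.
\end{proof}

\begin{remark}\label{rem:reson}
If $|V|\lesssim\bra x^{-2-\epsilon_0}$, the above argument and \eqref{eq:katoineq} show that an $\dot H^1$ solution of $Hu=0$ is bounded. Repeated use of \eqref{eq:katoineq} then gives $|u|\lesssim\bra x^{2-n}$, and so $\bra x^{\frac{n-4}2-\epsilon}u\in L^2$ for all $\epsilon>0$. Thus the nonresonance assumption of \cite{D15} implies \eqref{eq:reg}.
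\end{remark}

\subsection{Potentials in Lebesgue spaces}

The counterexample consists of thin magnetic waveguides. Quasimodes built on a transverse harmonic oscillator were used for slowly decaying potentials in \cite{GVV}, \cite{FG}.

\begin{proof}[Proof of Theorem \ref{the:counter}]
Let $V=0$, and let $\|A\|_{L^n}$ be so small that \eqref{eq:equiv} holds with constants depending only on $n$. Put $s=\frac1q-\frac1p$. If \eqref{eq:str1} holds with constant $C_0$, every solution of $u_{tt}+Hu=0$ satisfies
\begin{equation}\label{eq:C0}
  \||D|^su\|_{L^pL^q}\lesssim C_0\big(\|u(0)\|_{\dot H^{1/2}}+\|u_t(0)\|_{\dot H^{-1/2}}\big).
\end{equation}
Suppose that, for some $T\ge2$,
\begin{equation}\label{eq:tube}
  A=-\tfrac12\lambda|x'|^2e_1\quad\text{on the tube}\quad|x_1|<2T,\quad|x'|<\delta:=\lambda^{-\frac12}\log\lambda .
\end{equation}
We claim that if $\lambda\ge\lambda_0(n,T)$, then $C_0\gtrsim(\log T)^{1/p}$.

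In the variables $y=(\lambda(x_1+t),\lambda^{1/2}x')$ we have $dx=J\,dy$ with $J=\lambda^{-(n+1)/2}$, and inside the tube
\begin{equation*}
  \partial_t^2+H=\lambda\mathcal L+\partial_t^2+\tfrac14|y'|^4,\qquad
  \mathcal L=2\partial_t\partial_{y_1}-\Delta_{y'}-i|y'|^2\partial_{y_1}.
\end{equation*}
Fix $0\ne g\in C_c^\infty(1,2)$. The function
\begin{equation*}
  \Phi(t,y)=\int e^{iky_1+it\nu(k)-\sqrt k|y'|^2/2}g(k)\,dk,\qquad\nu(k)=\frac{n-1}{2\sqrt k},
\end{equation*}
solves $\mathcal L\Phi=0$. It is a Schwartz function of $y$, locally uniformly in $t$, with constant $L^2$ norm. Let $v(t,x)=\Phi(t,y)$, and let $u$ be the solution of $u_{tt}+Hu=0$ with the same Cauchy data as $v$. The right side of \eqref{eq:C0} is then $\lesssim C_0(\lambda J)^{1/2}$.

If we cut $v$ off smoothly to $|y|<\log\lambda$, it is supported in the tube for $0\le t\le T$. As $\lambda\to\infty$, the cutoff changes $v$ by $o(\lambda J^{1/2})$ in the energy norm, and the truncated function solves the equation up to an error of $L^2$ norm $o(\lambda J^{1/2})$. The energy estimate gives $\|u(t)-v(t)\|_{\dot H^1}=o(\lambda J^{1/2})$ on $[0,T]$. Since $\hat v$ is supported in $\xi_1\ge\lambda$, we have $\|v(t)\|_{\dot H^{-1}}\lesssim\lambda^{-1}J^{1/2}$. Hence, for $\lambda\ge\lambda_0(n,T)$,
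\begin{equation}\label{eq:pair}
  |(u(t),v(t))|\gtrsim J,\qquad0\le t\le T .
\end{equation}

Next, $|D|^{-s}v=\lambda^{-s}\Phi_s(t,y)$, where $\hat\Phi_s(t,\xi)=e^{it\nu(\xi_1)}\Psi(\xi)$, and $\Psi$ is supported in $1\le\xi_1\le2$ and bounded in the Schwartz class uniformly in $\lambda$. Thus $\|\Phi_s(t)\|_{L^2}\lesssim1$. The Cauchy--Schwarz inequality with the weight $\bra{y_1/\bra t}\bra{y'}^n$ and Plancherel's theorem give $\|\Phi_s(t)\|_{L^1}\lesssim\bra t^{1/2}$. Therefore $\|\Phi_s(t)\|_{L^{q'}}\lesssim\bra t^d$, with $d=\frac12-\frac1q$. By \eqref{eq:pair} and the identity $s-\frac12=-\frac{n+1}2d$,
\begin{equation*}
  \||D|^su(t)\|_{L^q}\gtrsim\lambda^sJ^{\frac1q}\bra t^{-d}=(\lambda J)^{\frac12}\bra t^{-d},\qquad0\le t\le T .
\end{equation*}
Since $pd=\frac2{n-1}\le1$, the claim follows.

On the tube $|A|\le\log^2\lambda$. The tube is covered by $O(T/\delta)$ balls of radius $2\delta$ with bounded overlap, so there \eqref{eq:A} holds with $c_k=2\delta\log^2\lambda$. For fixed $T$, $\epsilon>0$ and $r<\infty$, both $\sum c_k^{1+\epsilon}$ and the $L^r$ norm of $A$ on the tube tend to $0$ as $\lambda\to\infty$.

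Now choose disjoint balls $B^j$, $j\ge2$, inside the unit ball. Take the potential \eqref{eq:tube} with $T=j$ and $\lambda=\lambda_j$, extended by zero outside the tube. Let $A_j$ be its image under the map $A\mapsto\rho A(\rho(\cdot-x_0))$ which carries $B(0,4j)$ onto $B^j$. This map does not change the coefficients $c_k$, the $L^n$ norm, or the best constant in \eqref{eq:str1}. Given a small $\epsilon_1>0$, we take $\lambda_j\ge\lambda_0(n,j)$ so large that the covering balls lie in $B^j$, and that $\|A_j\|_{L^{n+j}}$ and the $\ell^{1+1/j}$ norm of the coefficients are less than $2^{-j}\epsilon_1$. Then $A=\sum A_j$ has the stated integrability and summability properties. By the claim, $C_0\gtrsim(\log j)^{1/p}$ for every $j$, so \eqref{eq:str1} fails when $p<\infty$.
\end{proof}

\end{document}
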